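\documentclass[11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prb}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OPT}{\mathrm{OPT}}
\newcommand{\hOPT}{\widehat{\mathrm{OPT}}}
\newcommand{\un}{\mathsf{u}}
\newcommand{\cA}{\mathcal{A}}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\Maj}{Maj}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\poly}{poly}

\title{Optimal Sample Complexity for Max-CSP}
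\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find, up to an absolute constant factor, how many variables must be sampled from a
constraint satisfaction problem for the optimum of the induced instance to estimate the true optimum.
For arity $r$, alphabet size $q$, payoffs in $[0,1]$, normalized additive error $\varepsilon$ and
failure probability $\delta$, this number is
\[
  \Theta\!\left(\frac{r^{5/2}\log^2 q+r\log(1/\delta)}{\varepsilon^2}\right).
\]
The case $r=q=2$ contains the $O(\varepsilon^{-2})$ bound of Bender and Krauthgamer for uniform
sampling in Max-Cut. For general instances, the best previous bounds were $O(\varepsilon^{-2})$ with a
constant that grows at least like $q^r$, and $\widetilde O(r^{12}\varepsilon^{-6}\log^2q)$.
We also show that $O(\varepsilon^{-2}\log(1/\delta))$ uniformly sampled vertices suffice for
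Max-$q$-Cut, whatever the number of parts.
\end{abstract}

\section{Introduction}

The maximum constraint satisfaction problem (Max-CSP) asks for a labeling of variables that
collects as much payoff as possible from a family of local constraints.
An instance of arity $r\ge2$ and alphabet size $q\ge2$ consists of a set $V$ of $n$ variables and a
function $f\colon(V\times[q])^r\to[0,1]$ that vanishes whenever two of its arguments involve the same
variable. Its normalized optimum is
\[
  \OPT:=\max_{x\in[q]^V}\ \frac1{n^r}\sum_{v_1,\ldots,v_r\in V}
  f\bigl((v_1,x_{v_1}),\ldots,(v_r,x_{v_r})\bigr).
\]
For a graph with edge weights $A_{uv}\in[0,1]$, the payoff
$f((u,a),(v,b))=A_{uv}\mathbf 1_{a\ne b}$ gives Max-$q$-Cut, and $q=2$ gives Max-Cut.

Many such problems are NP-hard to approximate within some constant factor~\cite{hastad01}.
Additive approximation of $\OPT$ is much easier, and it yields approximation schemes for dense
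instances~\cite{akk99}. Our subject is the estimation of $\OPT$ within $\pm\varepsilon$, with
probability at least $1-\delta$, from a small part of the instance.

\subsection{Sublinear algorithms for Max-CSP}

The standard estimator draws $k$ variables $X_1,\ldots,X_k$ independently and uniformly, and solves the
instance that they induce:
\begin{equation}\label{eq:estimator}
  \hOPT_k:=\max_{x\in[q]^k}\ \frac1{k^r}\sum_{i_1,\ldots,i_r\in[k]}
  f\bigl((X_{i_1},x_{i_1}),\ldots,(X_{i_r},x_{i_r})\bigr).
\end{equation}
The labels are chosen after the sample is seen, so the estimator can overfit. The task is to
determine by how much.

For a long time the best sample bounds were of order $\varepsilon^{-4}$, even for
Max-Cut~\cite{afkk03,rv07,ms08}.
Bender and Krauthgamer~\cite{bk26} obtained the optimal bound $O(\varepsilon^{-2})$ for Max-Cut, as
well as $O(\varepsilon^{-2}\log q)$ for Max-$q$-Cut.
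Two other papers reached $O(\varepsilon^{-2})$ at the same time: He~\cite{he26} for $r=q=2$, and Bei and
Wu~\cite{bw26} for all fixed $r$ and $q$. The constant of Bei and Wu contains a factor $q^r$.
When $r$ and $q$ grow, the best bound is $\widetilde O(r^{12}\varepsilon^{-6}\log^2q)$, due to
Bernasconi, Castiglioni, Celli, Farina, and Malavolta~\cite{bccfm26}.

Two questions remain.
Is the rate $\varepsilon^{-2}$ compatible with a polynomial dependence on $r$ and $\log q$?
If it is, what is the right polynomial?

\subsection{Our results}

We answer both questions, with no restriction on how the parameters relate to each other.

\begin{theorem}[Uniform sampling for Max-CSP, follows from Theorems~\ref{thm:main} and~\ref{thm:lower}]
\label{thm:intro}
There are absolute constants $c,C,\varepsilon_0>0$ with the following property.
Let $r,q\ge2$, $0<\varepsilon\le\varepsilon_0$ and $0<\delta\le1/3$, and put
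\[
  k^*:=\frac{r^{5/2}\log^2q+r\log(1/\delta)}{\varepsilon^2}.
\]
If $k\ge Ck^*$, then every instance satisfies $\Prb(|\hOPT_k-\OPT|>\varepsilon)\le\delta$.
If $1\le k\le ck^*$, then some instance violates this inequality.
\end{theorem}

Compared with~\cite{bw26}, the upper bound is exponentially smaller in both the arity and the
length of a label. Compared with~\cite{bccfm26}, it replaces $r^{12}\varepsilon^{-6}$ by
$r^{5/2}\varepsilon^{-2}$. We know of no earlier lower bound for this estimator that grows with $q$, or
faster than $r^2$.

\paragraph{Extensions.}
The upper bound allows an arbitrary distribution on the variables, used both for sampling and for
defining $\OPT$. Its main ingredient also removes the factor $\log q$ from the uniform-sampling bound
of~\cite{bk26} for Max-$q$-Cut.

\begin{theorem}[Max-$q$-Cut, follows from Theorem~\ref{thm:cut}]
Let $q\ge2$ and $0<\varepsilon,\delta\le1/3$. In a graph with weights in $[0,1]$, a uniform sample of
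$O(\varepsilon^{-2}\log(1/\delta))$ vertices estimates the Max-$q$-Cut value within $\pm\varepsilon n^2$
with probability at least $1-\delta$. The implied constant does not depend on $q$.
\end{theorem}

Our results concern bounded payoffs and the estimator~\eqref{eq:estimator}.
We do not treat the reweighted importance sampling or the cut recovery of~\cite{bk26}, and we do not
claim the lower bound for other estimators.

\subsection{Our techniques}

Following~\cite{bk26}, we regard a sample as a change in the weights of the variables, and reduce the
error to a sum of best-response payoffs with random signs. The analyses in~\cite{bk26,bw26} then apply a
contraction inequality, which costs a power of $q$ for general payoffs.
We ask instead how much information about the signs is needed to describe the best-response payoffs to a
given precision. We reveal the signs gradually, and charge each level of precision to one of two bounded
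resources: the entropy of the labels, or the spectrum of a linearized payoff matrix.
Because both resources telescope, no factor $\log(1/\varepsilon)$ is lost.

The lower bound explains the exponents. We hide $r^{3/2}$ binary matrices of side $\log_2q$, and each
label reports the product of one matrix with a vector. In a random $r$-tuple, a false report is exposed
with probability about $r^{-1/2}$. This is also the influence of one vote on a majority of $r$ votes, so
a majority reward does not make lying profitable. A sample, however, has about $r^{3/2}\log^2q$ free bits
with which to bias the votes, and the majority amplifies that bias by $\sqrt r$.

\subsection{Related work}

\paragraph{Estimating the optimum.}
Sampling for Max-Cut goes back to Goldreich, Goldwasser, and Ron~\cite{ggr98}, and was extended to Boolean
CSPs by Alon, Fernandez de la Vega, Kannan, and Karpinski~\cite{afkk03}.
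Two of our devices also appear in the recent work above. Bei and Wu~\cite{bw26} compare samples by repeated
halving, and He~\cite{he26} truncates the spectrum of the adjacency matrix at one threshold.

\paragraph{Large alphabets and free games.}
Barak, Hardt, Holenstein, and Steurer~\cite{bhhs11} studied large alphabets at fixed arity. Their sample
size is stated as $\poly(1/\varepsilon)\log q$ in Theorem~8.2 of the arXiv version, and is quoted in that form
in~\cite[Theorem~44]{aim14}. Our construction shows that a linear dependence on $\log q$ is impossible. It is
consistent with the form $\poly(\varepsilon^{-1}\log q)$ in which~\cite{bccfm26} cite the result.
The idea that two short answers can spot-check a quadratically longer string comes from the birthday
repetition of Aaronson, Impagliazzo, and Moshkovitz~\cite{aim14}. See also Golowich~\cite{gol26} for the
running time of free games.

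\paragraph{Information and chaining.}
Chaining with mutual information is due to Asadi, Abbe, and Verd\'u~\cite{aav18}, and its rate--distortion
form was developed by Liu~\cite{liu25} and Zadik~\cite{zad26}. Bounding a multiscale sum by a fraction of
itself follows van Handel~\cite{vh18}. Our notion of stability is a version of entropic
independence~\cite{ajkpv22}. Lemma~\ref{lem:decompose} is in the spirit of the measure decompositions
of~\cite{rt12,aus18,eld20}, and the use of a Gaussian channel to control a covariance is from~\cite{em22}.

\section{Sample Complexity for Max-CSP}
\label{sec:upper}

This section proves the upper bound. After stating it and outlining the argument
(Section~\ref{sec:overview}), we reduce it to an inequality for signed sums
(Section~\ref{sec:reduction}), which is proved in Sections~\ref{sec:cost}--\ref{sec:sum}.

We write $a\lesssim b$ if $a\le Cb$ for an absolute constant $C$, and put $L:=\log(2q)$.
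The integral of $\phi$ against a measure $\nu$ is $\nu(\phi)$. A function of several points is extended
multilinearly to signed measures, and $\nu^j$ denotes $j$ arguments equal to $\nu$.
Relative entropy is $\KL(\cdot\|\cdot)$ and mutual information is $I(\cdot;\cdot)$. For a nonnegative random
variable $Y$, let $\Ent(Y):=\E[Y\log Y]-\E Y\log\E Y$. The standard tools that we use are collected in
Appendix~\ref{app:tools}.

Fix a distribution $p$ on $V$. For $x\in[q]^V$ let $p_x$ be the law of $(v,x_v)$ with $v\sim p$, and set
$\OPT:=\max_xf(p_x^r)$. Draw $X_1,X_2,\ldots$ independently from $p$, and define $\hOPT_k$
by~\eqref{eq:estimator}. Averaging $f$ over the orders of its arguments changes neither optimum, so we
assume that $f$ is symmetric.

\begin{theorem}[Sampling approximates the Max-CSP value]\label{thm:main}
For all $k\ge1$ and $0<\delta<1$, with probability at least $1-\delta$,
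\[
  |\hOPT_k-\OPT|\lesssim\frac{r^{5/4}\log q+\sqrt{r\log(1/\delta)}}{\sqrt k}.
\]
\end{theorem}

\subsection{Proof overview}
\label{sec:overview}

We compare a sample of size $2k$ with a random half of it, selected by signs $\sigma\in\{\pm1\}^k$.
When the weights move from the whole sample to the half, the derivative of the optimum consists of two sums
of the form $\frac r{2k}\sum_i\sigma_ig(i)$. Here $g(i)$ is the centered payoff of a best response at the
$i$-th variable, and it depends on $\sigma$.

Such a sum is small if $g$ can be predicted from little information about $\sigma$. We measure this by a cost
$\Phi(t)$, which charges $1/t$ per unit of information and $t$ per unit of squared error. The signed sum is
controlled by the total of $\Phi(t)$ over a geometric sequence of values of $t$.

To bound this total, we build observations $U_0,U_1,\ldots$ under which the optimal labeling is more and more
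concentrated. A direct argument then bounds each level by a drop in entropy plus a fixed overhead. This is
enough for the first $O(\log(rq))$ levels. At later levels the payoff is almost linear, and we replace the
overhead by the spectral mass of the linearized payoff near $1/t$. Different levels see different parts of
the spectrum, so these terms have a bounded sum.

\subsection{Reduce the error to a signed sum}
\label{sec:reduction}

The following inequality takes the place of contraction.

\begin{theorem}[Signed sums of best responses]\label{thm:signed}
Let $k,N\ge1$, let $\Omega$ be a finite set with uniform distribution $\un$, and let
$W_z\colon\Omega^N\to[-1,1]$ for $z\in[k]\times[q]$. For each $\sigma\in\{\pm1\}^k$, let
$\mu_\sigma\le2q\un$ be a probability measure on $\Omega$, and let $a_\sigma(i)$ attain
\[
  g_\sigma(i):=\max_{a\in[q]}W_{i,a}(\mu_\sigma^N).
\]
Assume that for every $\sigma$,
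\begin{equation}\label{eq:hypothesis}
  \frac1k\sum_{i=1}^k\mu_\sigma^{\otimes N}\bigl(W_{i,a_\sigma(i)}^2\bigr)\le\frac1N.
\end{equation}
If the law of $\sigma$ has relative entropy $D$ with respect to the uniform law, then
\[
  \E\,\frac1k\sum_{i=1}^k\sigma_ig_\sigma(i)\lesssim\frac{N^{1/4}L+\sqrt{D/N}}{\sqrt k}.
\]
\end{theorem}

To meet the hypothesis, we center the payoff and average it over $2r$ points.

\begin{lemma}[Centered payoffs]\label{lem:center}
Let $f\colon\Omega^r\to[0,1]$ be symmetric and let $N=2r$. For $z\in\Omega$ and $\omega\in\Omega^N$, put
\[
  W_z(\omega):=\E_{|S|=r-1}f(z,\omega_S)-\E_{|S|=r}f(\omega_S),
\]
where $S$ is a uniform subset of $[N]$ of the indicated size. For every probability measure $\mu$,
\[
  W_z(\mu^N)=f(z,\mu^{r-1})-f(\mu^r),\qquad \E_{z\sim\mu}\,\mu^{\otimes N}(W_z^2)\le1/N.
\]
\end{lemma}

\begin{proof}
The identity is immediate. For the inequality, take the orthogonal (Hoeffding) decomposition
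$f(\omega_1,\ldots,\omega_r)=\sum_{T\subseteq[r]}f_{|T|}(\omega_T)$ under $\mu^{\otimes r}$. The weights
$w_d=\binom rd\|f_d\|_2^2$ satisfy $\sum_{d\ge1}w_d=\Var f\le1/4$. Let
$\theta_d=\binom rd/\binom Nd$ and $\theta'_d=\binom{r-1}d/\binom Nd=(1-d/r)\theta_d$, both at most $2^{-d}$.
Then
\[
  W_z(\omega)=\sum_{d=1}^r\Bigl(\theta'_{d-1}\sum_{|T|=d-1}f_d(z,\omega_T)
  -\frac dr\,\theta_d\sum_{|T|=d}f_d(\omega_T)\Bigr),
\]
with $T\subseteq[N]$. All terms are orthogonal, so the second moment is
\[
  \sum_{d=1}^rw_d\Bigl(\frac dr\theta'_{d-1}+\frac{d^2}{r^2}\theta_d\Bigr)
  \le\sum_{d=1}^rw_d\frac{3d2^{-d}}r\le\frac3{8r}.\qedhere
\]
\end{proof}

\begin{lemma}[Halving the sample]\label{lem:halving}
For every $\lambda\ge0$,
\[
  \log\E\exp\bigl(\lambda(\hOPT_k-\hOPT_{2k})\bigr)
  \lesssim\lambda\frac{r^{5/4}L}{\sqrt k}+\lambda^2\frac rk.
\]
\end{lemma}

\begin{proof}
Condition on $2k$ independent samples $X_{i,\pm}$, $i\in[k]$, and use them to view $f$ as a function on
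$\Omega^r$, where $\Omega=[k]\times\{\pm\}\times[q]$. Given $\sigma\in\{\pm1\}^k$, $s\in[0,1]$ and a labeling
$x$ of the samples, let $\mu_{s,x}$ give mass $(1\pm s\sigma_i)/(2k)$ to the point $(i,\pm,x_{i,\pm})$. Note
that $\mu_{s,x}\le2q\un$. Put $F(s)=\max_xf(\mu_{s,x}^r)$. With random samples and uniform $\sigma$, the pair
$(F(1),F(0))$ has the law of $(\hOPT_k,\hOPT_{2k})$.

Fix $s<1$ and a maximizer $x$, and write $\mu=\mu_{s,x}$. Since $f$ vanishes on repeated variables, the
objective depends on the label $a$ of $(i,\pm)$ only through a positive multiple of
$f((i,\pm,a),\mu^{r-1})$. Hence $x_{i,\pm}$ maximizes this quantity, and we denote the maximum by
$m_\pm(i)$. As $F$ is a maximum of finitely many polynomials, for all but finitely many $s$ we have
\begin{equation}\label{eq:derivative}
  F'(s)=\frac r{2k}\sum_{i=1}^k\sigma_i\bigl(m_+(i)-m_-(i)\bigr).
\end{equation}

We may subtract $f(\mu^r)$ from both $m_+(i)$ and $m_-(i)$. Every point $(i,\pm,x_{i,\pm})$ has mass at least
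$(1-s)/(2k)$. By Lemma~\ref{lem:center}, each of the two families $\sqrt{(1-s)/2}\;W_{(i,\pm,a)}$ therefore
satisfies~\eqref{eq:hypothesis}. Apply Theorem~\ref{thm:signed} to them, with signs $\sigma$ and $-\sigma$
respectively, and integrate over $s$. Since $\int_0^1(1-s)^{-1/2}\,ds=2$, every law of $\sigma$ with relative
entropy $D$ satisfies
\[
  \E[F(1)-F(0)]\lesssim\bigl(r^{5/4}L+\sqrt{rD}\bigr)/\sqrt k.
\]
The variational formula~\eqref{eq:gibbs} gives the claim conditionally on the samples, and hence also
unconditionally.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:signed}]
We may assume $k\ge r^{5/2}$, since the error is at most $1$. The sampled objective is affine in the
distribution of labels among the copies of any one variable, so some optimal labeling is constant on copies.
Thus $\hOPT_k$ is the optimum with $p$ replaced by the empirical distribution, and it tends to $\OPT$ almost
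surely. It follows that
\[
  \hOPT_k-\OPT=\sum_{j\ge0}\bigl(\hOPT_{2^jk}-\hOPT_{2^{j+1}k}\bigr).
\]
Use H\"older's inequality with exponents proportional to $2^{j/2}$, and then Fatou's lemma. This shows that
$\hOPT_k-\OPT$ obeys the bound of Lemma~\ref{lem:halving} with a larger constant. The exponential Markov
inequality now gives the upper tail.

For the lower tail, restrict a fixed optimal labeling to the sample. Its average payoff $Y$ over $r$-tuples of
distinct indices is a $U$-statistic with mean $\OPT$, and $\hOPT_k\ge Y-r^2/k$. We conclude by Hoeffding's
inequality for $U$-statistics, since $r^2/k\le r^{5/4}/\sqrt k$.
\end{proof}

\subsection{Bound the signed sum by a description cost}
\label{sec:cost}

The rest of this section proves Theorem~\ref{thm:signed}. We drop the subscript $\sigma$ and write
$h(z):=W_z(\mu^N)$. Let $J$ be uniform on $[k]$ and independent of everything else, and put $Z:=(J,a(J))$.
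Thus $g(J)=h(Z)$, and $\E g(J)^2\le1/N$ by~\eqref{eq:hypothesis}.

An \emph{observation} is a random variable $U$ jointly distributed with $\sigma$. Define
\[
  \err(U):=\E\bigl(g(J)-\E[g(J)\mid U,J]\bigr)^2,\qquad
  \Phi(t):=\min_U\Bigl\{\frac{I(\sigma;U)}t+t\err(U)\Bigr\},
\]
and $S(t):=\sum_{\ell\ge0}\Phi(16^\ell t)$. Both terms in $\Phi$ are averages of continuous functions of the
posterior law of $\sigma$. By compactness and Carath\'eodory's theorem, the minimum is attained by a
finite-valued $U$. The choice $U=\sigma$ shows that $S(t)<\infty$.

\begin{lemma}[Chaining]\label{lem:chaining}
For $t>0$ and $S':=S(t)+t/N$,
\[
  \E\,\sigma_Jg(J)\lesssim\bigl(S'+\sqrt{DS'/t}\,\bigr)/\sqrt k.
\]
\end{lemma}

\begin{proof}
Let $t_\ell=16^\ell t$. Take minimizers for $\Phi(t_0),\Phi(t_1),\ldots$ that are conditionally independent
given $\sigma$, and let $U_\ell$ consist of the first $\ell+1$ of them. Write $I_\ell=I(\sigma;U_\ell)$,
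$e_\ell=\err(U_\ell)$ and $e_{-1}=1/N$. Then $I_\ell\le\sum_{j\le\ell}t_j\Phi(t_j)$ and
$e_\ell\le\Phi(t_\ell)/t_\ell$. Hence both $\sum_{\ell\ge0}I_\ell/t_\ell$ and
$\sum_{\ell\ge0}t_\ell e_{\ell-1}$ are $O(S')$.

Pinsker's inequality and superadditivity of relative entropy with respect to a product law give
$\sum_i\E(\E[\sigma_i\mid U_\ell])^2\le2(I_\ell+D)$. Expand $g(J)$ into the increments of
$\E[g(J)\mid U_\ell,J]$, starting from $0$. The $\ell$-th increment has second moment at most $e_{\ell-1}$, so
\[
  \E\,\sigma_Jg(J)\le\sum_{\ell\ge0}\sqrt{2(I_\ell+D)e_{\ell-1}/k}.
\]
Cauchy--Schwarz over $\ell$ completes the proof.
\end{proof}

Put $t_*:=N^{5/4}L$. It remains to show that $S(t_*)\lesssim N^{1/4}L$, and this will follow from a recursion.

\begin{lemma}[Recursion for the total cost]\label{lem:recursion}
For every $t\ge t_*$, we have $S(4t)\le\frac34S(t)+O(N^{1/4}L)$.
\end{lemma}

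\subsection{Reveal the signs gradually}
\label{sec:reveal}

Call a random probability vector $\nu$ \emph{$\tau$-stable} if every change of measure $\Prb'\ll\Prb$
satisfies
\[
  \tau\KL(\E'\nu\,\|\,\E\nu)\le\KL(\Prb'\,\|\,\Prb).
\]
By data processing, this depends only on the law of $\nu$ and passes to conditional expectations of $\nu$.
Write $\bar\nu=\E\nu$. Two applications of~\eqref{eq:gibbs} give the first inequality below, and expanding
around $\phi=0$ gives the variance bound:
\begin{equation}\label{eq:stable}
  \log\E e^{\tau\nu(\phi)}\le\tau\log\bar\nu(e^\phi)\le\tau\bar\nu(e^\phi-1),
  \qquad \Var\nu(\phi)\le\bar\nu(\phi^2)/\tau.
\end{equation}

\begin{lemma}[Stable refinement]\label{lem:decompose}
Let $\nu^1,\ldots,\nu^s$ be probability vectors determined by $\sigma$, and let $\tau_1,\ldots,\tau_s>0$.
Every finite-valued observation $U$ has a finite-valued refinement $U'$ such that each $\nu^j$ is
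$\tau_j$-stable conditionally on every value of $U'$, and
\[
  I(\sigma;U'\mid U)\le\sum_j\tau_j\,\E\KL\bigl(\E[\nu^j\mid U']\,\big\|\,\E[\nu^j\mid U]\bigr).
\]
\end{lemma}

\begin{proof}
For a law $\rho$ of $\sigma$, let $\mathcal J(\rho)=\mathcal H(\rho)-\sum_j\tau_j\mathcal H(\E_\rho\nu^j)$,
where $\mathcal H$ is Shannon entropy. A mixture $\rho=\sum_iw_i\rho_i$ satisfies
\begin{equation}\label{eq:split}
  \sum_iw_i\mathcal J(\rho_i)-\mathcal J(\rho)
  =\sum_iw_i\Bigl(\sum_j\tau_j\KL(\E_{\rho_i}\nu^j\|\E_\rho\nu^j)-\KL(\rho_i\|\rho)\Bigr).
\end{equation}
For each posterior $\rho$ given $U$, choose a finite mixture that maximizes~\eqref{eq:split}; it exists by
compactness and Carath\'eodory's theorem. Let $U'$ also record the component. The maximum is nonnegative,
which is the information bound.

No component $\rho_i$ gains from a further split. Given $\rho'\ll\rho_i$ and small $\eta>0$, write
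$\rho_i=\eta\rho'+(1-\eta)\rho''$, so that $\KL(\rho''\|\rho_i)=O(\eta^2)$. Apply~\eqref{eq:split} to this
split, divide by $\eta$, and let $\eta\to0$. We get
$\sum_j\tau_j\KL(\E_{\rho'}\nu^j\|\E_{\rho_i}\nu^j)\le\KL(\rho'\|\rho_i)$, which gives stability.
\end{proof}

Fix $t\ge t_*$, and put
\[
  t_\ell:=16^\ell t,\qquad\kappa_\ell:=t_\ell/N^{3/4}\ge16^\ell\sqrt N L,\qquad
  n_\ell:=\lceil t_\ell^{2/3}\rceil.
\]
Let $\ell_*$ be the first level with $t_\ell\ge(2Nq)^{C_0}$, where $C_0$ is a large absolute constant. Then
$\ell_*\lesssim L+\log N$. Let $\pi^0$ be the law of $Z$ given $\sigma$. Starting from a constant $U_{-1}$, we
obtain $U_\ell$ from $U_{\ell-1}$ in three moves, each with fresh randomness.
\begin{enumerate}
\item Append a minimizer for $\Phi(t_\ell)$.
\item If $\ell\ge\ell_*$, append $N+1$ batches of $n_\ell$ independent draws from $\mu$.
\item Apply Lemma~\ref{lem:decompose} so that, given $U_\ell$, the measures $\mu$ and $\pi^0$ are
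$t_\ell$-stable and $\mu^{\otimes N}$ is $\kappa_\ell$-stable.
\end{enumerate}
We write $\E_\ell$ and $\Ent_\ell$ for the operations conditioned on $U_\ell$, and $\mu_\ell,h_\ell,g_\ell$ for
the conditional means of $\mu,h,g$.

The measures $\mu$, $\pi^0$ and $\mu^{\otimes N}$ have relative entropy at most $L$, $L$ and $NL$ from uniform.
By the chain rule, these numbers bound the totals over all levels of the corresponding $\KL$ terms in
Lemma~\ref{lem:decompose}. Each draw in the second move carries information at most $L$, and
$\sum_{\ell\ge\ell_*}(N+1)n_\ell L/t_\ell\lesssim1$. Summing geometric series, we get
\begin{equation}\label{eq:budget}
  \sum_{\ell\ge0}\frac{I(\sigma;U_\ell)}{t_\ell}\le2S(t)+O(N^{1/4}L),
  \qquad t_\ell\err(U_\ell)\le\Phi(t_\ell).
\end{equation}

Define $\beta_\ell(i):=\E_\ell[h(i,a(i))-h_\ell(i,a(i))]$. Then
\begin{equation}\label{eq:sandwich}
  \max_ah_\ell(i,a)\le g_\ell(i)=\sum_a\Prb(a(i)=a\mid U_\ell)\,h_\ell(i,a)+\beta_\ell(i).
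\end{equation}
The next lemma is the source of the exponent $1/4$.

\begin{lemma}[Errors of the posterior means]\label{lem:coarse}
\[
  \sum_{\ell<\ell_*}t_\ell\err(U_\ell)+\sum_{\ell\ge0}t_\ell\,\E\beta_\ell(J)^2\lesssim N^{1/4}L.
\]
\end{lemma}

\begin{proof}
Let $v(z)=\mu^{\otimes N}(W_z^2)\in[0,1]$ and $v_\ell=\E_\ell v$. By~\eqref{eq:hypothesis}, $\E v(Z)\le1/N$.

\paragraph{Bound the posterior second moments.}
Apply~\eqref{eq:stable} with $\phi=-W_z^2$, and use $e^{-x}-1\le-x/2$ on $[0,1]$. Given $U_\ell$, the event
$v_\ell(z)-2v(z)>2y/\kappa_\ell$ then has probability at most $e^{-y}$. A union bound over the $q$ labels gives
$\|(v_\ell(Z)-2v(Z))_+\|_2\lesssim L/\kappa_\ell$. Therefore
\begin{equation}\label{eq:second-moments}
  \E v_\ell(Z)\lesssim\frac1N+\frac L{\kappa_\ell},\qquad
  \Bigl\|\sup_\ell v_\ell(Z)\Bigr\|_2\lesssim\|v(Z)\|_2+\sum_\ell\frac L{\kappa_\ell}\lesssim\frac1{\sqrt N}.
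\end{equation}

\paragraph{Bound the information about the label.}
Let $P_\ell$ be the posterior probability of the true label $a(J)$ given $(U_\ell,J)$. Stop each label when
its posterior probability first falls to $y$ or below. This shows that $\Prb(\inf_\ell P_\ell<y)\le qy$, and so
$\|\sup_\ell\log(1/P_\ell)\|_2\lesssim L$. Let $\iota_\ell$ be the relative entropy of the law of $U_{\ell+1}$
given $(U_\ell,Z)$ with respect to its law given $U_\ell$. By Bayes' rule,
$\iota_\ell=\E[\log(P_{\ell+1}/P_\ell)\mid U_\ell,Z]$, and hence
\[
  \E\Bigl[\sum_{j\ge\ell}\iota_j\Bigm|U_\ell,Z\Bigr]\le\log(1/P_\ell).
\]
In particular $\E\iota_\ell^2\lesssim L^2$. With $v^*_\ell=\max_{j\le\ell}v_j(Z)$ and $v^*_{-1}=0$, summation by
parts and Cauchy--Schwarz give
\[
  \sum_\ell\E\,v_\ell(Z)\iota_\ell\le\E\sum_\ell(v^*_\ell-v^*_{\ell-1})\log(1/P_\ell)\lesssim L/\sqrt N.
\]
So the numbers $b_\ell:=\E\,v_\ell(Z)\iota_\ell+L^2/\kappa_\ell$ satisfy $\sum_\ell b_\ell\lesssim L/\sqrt N$.

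\paragraph{Bound the increments.}
Let $\Delta_\ell=h_{\ell+1}-h_\ell$. By~\eqref{eq:stable} and Jensen's inequality,
$\log\E_\ell e^{\lambda\Delta_\ell(z)}\le\lambda^2v_\ell(z)/\kappa_\ell$ for $|\lambda|\le\kappa_\ell$.
Combining this with~\eqref{eq:gibbs} and optimizing $\lambda$ yields
\[
  \bigl|\E[\Delta_\ell(Z)\mid U_\ell,Z]\bigr|\le2\sqrt{v_\ell(Z)\iota_\ell/\kappa_\ell}+2\iota_\ell/\kappa_\ell.
\]
Define $Y(z)\ge0$ by $|\Delta_\ell(z)|=2\sqrt{v_\ell(z)Y(z)/\kappa_\ell}+2Y(z)/\kappa_\ell$. The same
exponential bound gives $\Prb(Y(z)>y\mid U_\ell)\le2e^{-y}$. Hence $\E[Y(Z)\mid U_\ell,Z]\lesssim1+\iota_\ell$
by~\eqref{eq:gibbs}, and $\E Y(Z)^2\lesssim L^2$ by a union bound. Altogether,
\begin{equation}\label{eq:increments}
  \kappa_\ell\,\E\bigl(\E[\Delta_\ell(Z)\mid U_\ell,Z]\bigr)^2\lesssim b_\ell,
  \qquad\kappa_\ell\,\E\Delta_\ell(Z)^2\lesssim b_\ell+1/N.
\end{equation}

\paragraph{Sum the increments.}
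By stability, $h-h_\ell=\sum_{j\ge\ell}\Delta_j$ in $L^2$. The first bound in~\eqref{eq:increments} and the
triangle inequality give $\kappa_\ell\E\beta_\ell(J)^2\lesssim\sum_{j\ge\ell}4^{\ell-j}b_j$.

Next, let $\tilde g,\tilde h$ come from a conditionally independent copy of $\sigma$ given $U_\ell$. Then
$\err(U_\ell)=\E(g(J)-\tilde g(J))_+^2$ and $g(J)-\tilde g(J)\le h(Z)-\tilde h(Z)$. Given $U_\ell$, the copy is
independent of $Z$, so $\E(\tilde h(Z)-h_\ell(Z))^2\le\E v_\ell(Z)/\kappa_\ell$. With~\eqref{eq:second-moments}
and the second bound in~\eqref{eq:increments}, we obtain
$\kappa_\ell\err(U_\ell)\lesssim1/N+\sum_{j\ge\ell}4^{\ell-j}b_j$. The sum in the lemma is therefore
$\lesssim N^{3/4}(\ell_*/N+L/\sqrt N)\lesssim N^{1/4}L$.
\end{proof}

\subsection{Compress one step of a linear payoff}
\label{sec:compress}

The term $1/N$ in the last estimate cannot be summed over all levels. The following lemma will replace it by
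summable quantities. The notation of this subsection is local to it.

Let $\mu'$ be a $t$-stable random probability vector on $\Omega$, with finitely many values and mean $\mu$.
We discard the points where $\mu$ vanishes. Let $K$ be a matrix with rows $K_z\colon\Omega\to[-B,B]$, and let
$\pi$ be a positive weight on the rows, of total mass at most $2$. Define
\[
  \alpha(z):=1+\mu(K_z^2),\qquad\gamma(\omega):=1+\sum_z\pi(z)K_z(\omega)^2.
\]
Let $\lambda_j$ be the eigenvalues of $\sum_z\pi(z)K_z\otimes K_z$ on $L^2(\mu)$, with orthonormal
eigenfunctions $\psi_j$, and set
\[
  \cA:=\frac1t\sum_j\min\bigl\{(t\lambda_j)^{3/4},(t\lambda_j)^{5/4}\bigr\},\qquad
  H:=\sum_\omega\gamma(\omega)\Ent(\mu'(\omega)),\qquad d:=\E\KL(\mu'\|\mu).
\]
Note that $d=\sum_\omega\Ent(\mu'(\omega))\le H$.

\begin{lemma}[Compression]\label{lem:compress}
Let $B,Q\ge2$ and $t\ge(BQ)^C$, where $C$ is a large absolute constant. There is an observation $G$ of $\mu'$
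with
\begin{equation}\label{eq:rate}
  I(\mu';G)/t\lesssim\cA+d\log B+t^{-1/2},
\end{equation}
whose errors $e_z:=\mu'(K_z)-\E[\mu'(K_z)\mid G]$ have the following property. For every random weight
$0\le\pi'\le Q\pi$ with mean $\pi$, which may depend on $(\mu',G)$ in any way,
\begin{equation}\label{eq:distortion}
  t\,\E\sum_z\pi'(z)e_z^2\lesssim\cA+H+\sum_z\alpha(z)\Ent(\pi'(z))+t^{-1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Inner products and unmarked norms are those of $L^2(\mu)$. Write $\mu'/\mu=(1+\xi)^2$ with $\xi\ge-1$. Since
$(\sqrt x-1)^2\le x\log x-x+1$, we have $\mu(\omega)\E\xi(\omega)^2\le\Ent(\mu'(\omega))$, and so
$\E\|\xi\|^2\le d$. Call $j$ \emph{large} if $\lambda_j>1/t$ and \emph{small} otherwise. There are at most
$t\cA$ large indices.

\paragraph{Define the observation.}
It has three parts, with independent noise.
\begin{enumerate}
\item Reveal $Y=\sqrt t\,\xi+\Gamma$, where $\Gamma$ is a standard Gaussian vector in $L^2(\mu)$. The residual is
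$\zeta:=\xi-\E[\xi\mid Y]=(\E[\Gamma\mid Y]-\Gamma)/\sqrt t$. Thus, for every $\phi$ and $s\ge2$,
\begin{equation}\label{eq:gaussian}
  \bigl(\E|\langle\phi,\zeta\rangle|^s\bigr)^{1/s}\lesssim\|\phi\|\sqrt{s/t}.
\end{equation}
\item For each large $j$, reveal $t\sqrt{\lambda_j}\langle\psi_j,\zeta\rangle$ and
$t\sqrt{\lambda_j}\,\mu'(\psi_j)$, each with standard Gaussian noise added.
\item Let $b$ be the least number of the form $2^it^{-2/3}$, with $i\ge0$ an integer, such that $b\ge\|\xi\|^2$.
Put $\rho=\min\{1,B\sqrt b\}$ and $M=\lceil t\rho b\rceil\le2t\rho b$. Reveal $b$ and $M$ independent draws
$\omega_1,\ldots,\omega_M$ from $\xi^2\mu/b$. The missing mass is placed on an extra point $*$, where every
$K_z$ vanishes.
\end{enumerate}

\paragraph{Bound the information.}
By~\eqref{eq:channel}, the first part carries information at most $td/2$. The signals in the second part have
variance $O(t\lambda_j)$, by~\eqref{eq:gaussian} and~\eqref{eq:stable}. They therefore add
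$\lesssim\sum_{j\text{ large}}\log(1+t\lambda_j)\lesssim t\cA$. The number $b$ takes $O(\log t)$ values. Given
$\mu'$, the relative entropy of one draw with respect to $(\mu+\delta_*)/2$ is at most
\[
  \log2+\log_+(1/b)+\mu(\xi^2\log_+\xi^2)/b.
\]
Here $\mu(\xi^2\log_+\xi^2)\lesssim\KL(\mu'\|\mu)$, because $\xi^2>1$ only where $\mu'>4\mu$. Moreover,
$\rho(1+\log_+(1/b))\lesssim\log B$ and $b\le2\|\xi\|^2+t^{-2/3}$. The third part thus adds
$\lesssim\log t+t(d+t^{-2/3})\log B$, which proves~\eqref{eq:rate}.

\paragraph{Bound the error under the fixed weights.}
We claim that
\begin{equation}\label{eq:fixed}
  t\sum_z\pi(z)\E e_z^2=t\sum_j\lambda_j\,\E\Var(\mu'(\psi_j)\mid G)\lesssim\cA+H.
\end{equation}
By the second part of $G$, each large index contributes at most $1/t$, for a total of at most $\cA$.
For the others, let $T=\sum_{j\text{ small}}\lambda_j\psi_j\otimes\psi_j$. Its squared norm in
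$L^2(\mu\otimes\mu)$ is at most $\cA/t$. It is positive semidefinite with $T(\omega,\omega)\le\gamma(\omega)$, so
$|T(\omega,\omega')|\le(\gamma(\omega)+\gamma(\omega'))/2$.

Write $\E[\mu'\otimes\mu']=(1+\eta)^2\,\mu\otimes\mu$, where $\eta\ge-1$ is symmetric. Stability, applied to the
change of measure with density $\mu'(\omega)/\mu(\omega)$, gives
\[
  \mu(\omega)\sum_{\omega'}\mu(\omega')\eta(\omega,\omega')^2\le\Ent(\mu'(\omega))/t.
\]
Consequently,
\[
  t\sum_{j\text{ small}}\lambda_j\Var\mu'(\psi_j)=t\,(\mu\otimes\mu)\bigl(T(2\eta+\eta^2)\bigr)
  \le2\sqrt{\cA d}+H,
\]
and~\eqref{eq:fixed} follows.

\paragraph{Pass to the random weights.}
Let $\exp_Q(y)$ equal $e^y$ for $y\le\log Q$, and continue it along its tangent line beyond that point. Then
$wy\le w\log w-w+\exp_Q(y)$ for $0\le w\le Q$. The function $\Theta(x):=\exp_Q(x^2)-1-x^2$ is even and convex,
and
\[
  0\le\Theta(x)\le x^4\exp(\min\{x^2,\log Q\}).
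\]
Let $c_z=c\sqrt{t/\alpha(z)}$ for a small absolute constant $c$. Take $w=\pi'(z)/\pi(z)$ and $y=c_z^2e_z^2$, and
average to get
\[
  c^2t\,\E\,\pi'(z)e_z^2\le\alpha(z)\Ent(\pi'(z))+c^2t\,\pi(z)\E e_z^2+\pi(z)\alpha(z)\E\Theta(c_ze_z).
\]
In view of~\eqref{eq:fixed}, only the last term remains to be summed over $z$.

We have $\mu'(K_z)=\mu(K_z)+2\langle K_z,\xi\rangle+\mu(K_z\xi^2)$. Estimate $\xi$ by $\E[\xi\mid Y]$ plus the
noisy large coordinates of $\zeta$, and estimate the last term by $(b/M)\sum_iK_z(\omega_i)$. This estimator is
a function of $G$. Its error is $e'_z=2e^1_z+2e^2_z+e^3_z$, where
\begin{itemize}
\item $e^1_z=\sum_{j\text{ small}}\langle K_z,\psi_j\rangle\langle\psi_j,\zeta\rangle$;
\item $e^2_z$ is a centered Gaussian of variance
$\sum_{j\text{ large}}\langle K_z,\psi_j\rangle^2/(t^2\lambda_j)\le\alpha(z)/t$;
\item $e^3_z$ is the sampling error of the third part.
\end{itemize}
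Since $e_z=e'_z-\E[e'_z\mid G]$, convexity gives $\E\Theta(c_ze_z)\le\sum_{s=1}^3\E\Theta(12c_ze^s_z)$. It is
thus enough to prove, for $s=1,2,3$, that
\begin{equation}\label{eq:tails}
  \sum_z\pi(z)\alpha(z)\E\Theta(12c_ze^s_z)\lesssim\cA+H+t^{-1/2}.
\end{equation}

\paragraph{Bound the two Gaussian errors.}
For $s=1,2$, the variable $x=12c_ze^s_z$ is subgaussian with parameter $O(c)$; for $s=1$ this
is~\eqref{eq:gaussian}. Hence $\E\Theta(x)\le\|x\|_4^2\,\|x^2e^{x^2}\|_2\lesssim\|x\|_4^2$, and we only need to
bound $t\sum_z\pi(z)\|e^s_z\|_4^2$. For $s=2$ this is $O(\cA)$, because
$\sum_z\pi(z)\langle K_z,\psi_j\rangle^2=\lambda_j$.

For $s=1$, split $e^1_z=\sum_{i\ge0}x_{z,i}$, where $x_{z,i}$ collects the indices with
$t\lambda_j\in(16^{-i-1},16^{-i}]$. Zero eigenvalues contribute nothing. The eigenvalues in the $i$-th group sum
to at most $2^{i+1}\cA$. From $\E\|\zeta\|^2\le d$ and~\eqref{eq:gaussian} we get
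\[
  t\sum_z\pi(z)\|x_{z,i}\|_2^2\le16^{-i}d,\qquad t\sum_z\pi(z)\|x_{z,i}\|_8^2\lesssim2^i\cA.
\]
Since $\|x\|_4\le\|x\|_2^{1/3}\|x\|_8^{2/3}$, H\"older's inequality gives
$t\sum_z\pi(z)\|x_{z,i}\|_4^2\lesssim2^{-2i/3}(d+\cA)$. The triangle inequality over $i$ proves~\eqref{eq:tails}
for $s=1$.

\paragraph{Bound the sampling error.}
Condition on $\mu'$, and put $y=\mu(K_z^2\xi^2)\le B^2b$. Then $e^3_z$ is a sum of independent centered terms of
size at most $2B/(t\rho)\le2t^{-2/3}$, and
\[
  t\Var(e^3_z)\le y/\rho\le\max\{y,\sqrt y\}.
\]
Suppose that $y\le2\alpha(z)$. Then $x=12c_ze^3_z$ has variance $O(c^2)$, its squared variance is
$O(y/\alpha(z))$, and its summands are $O(t^{-1/6})$. For small $c$ and large $C$, Bernstein's inequality gives
$\E\exp(2\min\{x^2,\log Q\})\lesssim1$ and $\|x\|_8^4\lesssim y/\alpha(z)+t^{-2/3}$. By Cauchy--Schwarz,
$\alpha(z)\E\Theta(x)\lesssim y+B^2t^{-2/3}$.

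The event $y>2\alpha(z)$ forces $\mu'(K_z^2)>\mu(K_z^2)+2$, since $\xi^2\le1+\mu'/\mu$. By~\eqref{eq:stable}
with $\phi=K_z^2/B^4$, it has probability at most $e^{-t/B^4}$. We always have
$\alpha(z)\Theta(x)\lesssim Qt^2B^4$, so this event contributes $O(t^{-1/2})$. Finally,
$\sum_z\pi(z)\E\mu(K_z^2\xi^2)\le H$. This proves~\eqref{eq:tails} for $s=3$, and with it the lemma.
\end{proof}

\subsection{Sum over the levels}
\label{sec:sum}

We return to the observations $U_\ell$ of Section~\ref{sec:reveal}, and consider the levels $\ell\ge\ell_*$.
Call a quantity \emph{negligible} if its absolute value is $O((2Nq)^Ct_\ell^{-c})$, for absolute constants
$c,C>0$ that do not depend on $C_0$. If $C_0$ is large enough, each of the negligible quantities below sums to
$O(1)$ over $\ell\ge\ell_*$. Put
\[
  B:=2N,\qquad Q:=2qN^2,\qquad\pi:=\pi^0+\frac1{kqN^2},\qquad\pi_\ell:=\E_\ell\pi.
\]
Then $\pi$ has total mass at most $2$, and $2/(kQ)\le\pi\le2/k$.

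\subsection*{Step 1. Linearization}

Let $\nu_0,\ldots,\nu_N$ be the empirical measures of the batches drawn at level $\ell$. Define
\begin{align*}
  K_\ell(z,\omega)&:=\sum_{j=1}^NW_z(\nu_1,\ldots,\nu_{j-1},\delta_\omega-\nu_0,\nu_{j+1},\ldots,\nu_N),\\
  K^*(z,\omega)&:=\sum_{j=1}^NW_z(\mu^{j-1},\delta_\omega-\mu,\mu^{N-j}).
\end{align*}
Both are bounded by $B$, and $K_\ell$ is determined by $U_\ell$. Condition on $U_\ell$, and let
$\alpha_\ell,\gamma_\ell,\cA_\ell,H_\ell,d_\ell$ be the quantities of Section~\ref{sec:compress} for the matrix
$K_\ell$, the weight $\pi_\ell$, and the $t_\ell$-stable vector $\mu_{\ell+1}$ with mean $\mu_\ell$. Let
$\alpha^*,\gamma^*$ be defined by the same formulas from $K^*,\pi,\mu$.

\begin{lemma}[The payoff is almost linear]\label{lem:linear}
We have $h(z)=c_\ell(z)+\mu(K_\ell(z,\cdot))+R_\ell(z)$, where $c_\ell$ is determined by $U_\ell$ and
$t_\ell\E R_\ell(z)^2$ is negligible. For all $z$ and $\omega$, the random variables
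\[
  K_\ell(z,\omega)-K^*(z,\omega),\qquad\alpha_\ell(z)-\alpha^*(z),\qquad\gamma_\ell(\omega)-\gamma^*(\omega)
\]
have negligible $L^2$ norms. Moreover, $\E\,\pi_{\ell_*}(\alpha_{\ell_*})\lesssim1$ and
$\E\,\mu_{\ell_*}(\gamma_{\ell_*})\lesssim1$.
\end{lemma}

\begin{proof}
Telescoping twice shows that $h(z)$ equals
\begin{align*}
  &W_z(\nu_1,\ldots,\nu_N)+\sum_jW_z(\nu_1,\ldots,\nu_{j-1},\mu-\nu_j,\nu_{j+1},\ldots,\nu_N)\\
  &\quad+\sum_{i<j}W_z(\nu_1,\ldots,\nu_{i-1},\mu-\nu_i,\nu_{i+1},\ldots,\nu_{j-1},\mu-\nu_j,\mu^{N-j}).
\end{align*}
The first line has the form $c_\ell(z)+\mu(K_\ell(z,\cdot))$. Given $\sigma$ and the other batches, each term of
the second line is an average of $n_\ell^2$ orthogonal variables with second moments at most $1$. Thus
$\|R_\ell(z)\|_2\le N^2/n_\ell$, and $t_\ell\E R_\ell(z)^2\le N^4t_\ell^{-1/3}$.

Replacing the $\nu_j$ by $\mu$ one at a time gives
$\E[(K_\ell-K^*)(z,\omega)^2\mid\sigma]\lesssim N^4/n_\ell$. Next,
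\[
  \alpha_\ell(z)-\alpha^*(z)=(\mu_\ell-\mu)\bigl(K_\ell(z,\cdot)^2\bigr)
  +\mu\bigl(K_\ell(z,\cdot)^2-K^*(z,\cdot)^2\bigr).
\]
The first term has $L^2$ norm at most $B^2/\sqrt{t_\ell}$ by stability of $\mu$, and the second is controlled by
the previous bound. The argument for $\gamma_\ell$ is the same, using stability of $\pi^0$.

The $N$ summands of $K^*(z,\cdot)$ are the first-order Hoeffding components of $W_z$, so
$\mu(K^*(z,\cdot)^2)\le N\mu^{\otimes N}(W_z^2)$. By~\eqref{eq:hypothesis}, both $\pi(\alpha^*)$ and
$\mu(\gamma^*)$ are $O(1)$. Finally, $\E\,\pi_\ell(\alpha_\ell)=\E\,\pi(\alpha_\ell)$ and
$\E\,\mu_\ell(\gamma_\ell)=\E\,\mu(\gamma_\ell)$. These differ negligibly from $\E\,\pi(\alpha^*)$ and
$\E\,\mu(\gamma^*)$, because $\pi\le2/k$ and $\mu\le2q\un$.
\end{proof}

\subsection*{Step 2. Entropy and spectral bounds}

\begin{lemma}[The entropy terms telescope]\label{lem:entropy}
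\[
  \sum_{\ell\ge\ell_*}\E\Bigl[H_\ell+\sum_z\alpha_\ell(z)\Ent_\ell(\pi_{\ell+1}(z))\Bigr]\lesssim\log Q.
\]
\end{lemma}

\begin{proof}
Let $\Lambda_\ell=\pi_\ell\log(2/(k\pi_\ell))\in[0,2/k]$. Then
$\Ent_\ell(\pi_{\ell+1}(z))=\Lambda_\ell(z)-\E_\ell\Lambda_{\ell+1}(z)$, so the second term has expectation
$\E\sum_z\alpha_\ell(z)(\Lambda_\ell-\Lambda_{\ell+1})(z)$. By Lemma~\ref{lem:linear}, replacing $\alpha_\ell$ by
$\alpha^*$ changes this negligibly. The sum over $\ell$ then telescopes, and is at most
\[
  O(1)+\E\sum_z\alpha^*(z)\Lambda_{\ell_*}(z)\le O(1)+\E\sum_z\alpha_{\ell_*}(z)\Lambda_{\ell_*}(z)\lesssim\log Q,
\]
because $\Lambda_{\ell_*}\le\pi_{\ell_*}\log Q$.

For $H_\ell$, repeat the argument with $\gamma$ in place of $\alpha$ and with
$\Lambda_\ell=\mu_\ell\log(2q\un/\mu_\ell)\in[0,2q\un]$. In the last step, use
$\Lambda_{\ell_*}\le\mu_{\ell_*}\log Q+\un/N^2$, which follows from $x\log(y/x)\le y$, together with
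$\gamma_{\ell_*}\lesssim N^2$.
\end{proof}

\begin{lemma}[The spectral terms telescope]\label{lem:spectrum}
$\sum_{\ell\ge\ell_*}\E\cA_\ell\lesssim\log Q$.
\end{lemma}

\begin{proof}
Let $w_\ell=\max_{\ell_*\le j\le\ell}\pi_j$, and let $\lambda_{\ell,j}$ be the squared singular values of the
matrix $\sqrt{w_\ell(z)}\,K_\ell(z,\omega)\sqrt{\mu_\ell(\omega)}$. As $w_\ell\ge\pi_\ell$, they dominate the
eigenvalues that define $\cA_\ell$. By the Eckart--Young theorem, for $\tau>0$,
\[
  \Psi_\ell(\tau):=\sum_j\min\{\lambda_{\ell,j},1/\tau\}
  =\min_{K'}\Bigl\{\|K_\ell-K'\|^2_{L^2(w_\ell\otimes\mu_\ell)}+\frac{\rank K'}\tau\Bigr\}.
\]
We compare $\Psi_{\ell+1}(\tau)$ with $\Psi_\ell(\tau)$ by changing one ingredient of this minimum at a time.
\begin{itemize}
\item The rows of an optimal $K'$ may be taken to be orthogonal projections of the rows of the given matrix.
Hence replacing $w_{\ell+1}$ by $w_\ell$ lowers the minimum by at most $(w_{\ell+1}-w_\ell)(\alpha_{\ell+1})$.
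\item The square root of the minimum is a $1$-Lipschitz function of the matrix, and is at most its norm.
Since $w_\ell\le2/k$ and $\mu_{\ell+1}\le2q\un$, Lemma~\ref{lem:linear} shows that replacing $K_{\ell+1}$ by
$K_\ell$ has a negligible effect in expectation.
\item The minimum is concave in the column measure. Hence replacing $\mu_{\ell+1}$ by its conditional mean
$\mu_\ell$ does not lower the expectation.
\end{itemize}
Therefore $\E\Psi_{\ell+1}(\tau)\le\E\Psi_\ell(\tau)+\E(w_{\ell+1}-w_\ell)(\alpha^*)$, up to a negligible term
that does not depend on $\tau$. Also $\E\Psi_{\ell_*}(\tau)\le\E\,\pi_{\ell_*}(\alpha_{\ell_*})\lesssim1$.
Let $w_\infty=\sup_\ell w_\ell\le Q\pi_{\ell_*}$. Doob's maximal inequality gives
$\E_{\ell_*}w_\infty\le(1+\log Q)\pi_{\ell_*}$, and so
$\E\,w_\infty(\alpha^*)\le\E\,w_\infty(\alpha_{\ell_*})+O(1)\lesssim\log Q$. It follows that for every integer
$i$,
\[
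  \sum_{\ell\ge\ell_*}\E\bigl[\Psi_\ell(16^it_\ell)-\Psi_\ell(16^it_{\ell+1})\bigr]\lesssim\log Q.
\]
Let $s_{\ell,i}$ be the sum of those $\lambda_{\ell,j}$ with $16^it_\ell\lambda_{\ell,j}\in[1,16)$. The bracket
above is at least $15s_{\ell,i}/256$. Since $\cA_\ell\lesssim\sum_{i\in\mathbb Z}2^{-|i|}s_{\ell,i}$, the lemma
follows.
\end{proof}

\subsection*{Putting it together}

\begin{proof}[Proof of Lemma~\ref{lem:recursion}]
For $\ell<\ell_*$, we use the observation $U_\ell$, which gives
\begin{equation}\label{eq:early}
  \Phi(4t_\ell)\le\frac{I(\sigma;U_\ell)}{4t_\ell}+4t_\ell\err(U_\ell).
\end{equation}
For $\ell\ge\ell_*$, we use $(U_\ell,G)$, where $G$ comes from Lemma~\ref{lem:compress} applied conditionally on
$U_\ell$. Let tildes refer to a conditionally independent copy of $U_{\ell+1}$ given $(U_\ell,G)$. Since $G$ is
generated from $U_{\ell+1}$ and fresh randomness,
\[
  \err(U_\ell,G)=\err(U_{\ell+1})+\E\bigl(g_{\ell+1}(J)-\tilde g_{\ell+1}(J)\bigr)_+^2.
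\]
By~\eqref{eq:sandwich} and Jensen's inequality, the last term is at most
\[
  2\,\E\sum_z\pi_{\ell+1}(z)\bigl(h_{\ell+1}(z)-\tilde h_{\ell+1}(z)\bigr)^2+2\,\E\beta_{\ell+1}(J)^2.
\]
By Lemma~\ref{lem:linear}, $h_{\ell+1}(z)-\tilde h_{\ell+1}(z)$ equals $e_z-\tilde e_z$ up to two conditional
means of $R_\ell(z)$. Their contribution is negligible even after multiplication by $t_\ell$. By symmetry,
$\E\,\pi_{\ell+1}(z)\tilde e_z^2=\E\,\tilde\pi_{\ell+1}(z)e_z^2$. We may apply~\eqref{eq:distortion} with
$\pi'=\pi_{\ell+1}$ and with $\pi'=\tilde\pi_{\ell+1}$, which have the same law given $U_\ell$. Together
with~\eqref{eq:rate} and~\eqref{eq:budget}, this gives, up to a negligible term,
\begin{align*}
  \Phi(4t_\ell)\le{}&\frac{I(\sigma;U_\ell)}{4t_\ell}+\frac{\Phi(t_{\ell+1})}4\\
  &+C\,\E\Bigl[\cA_\ell+H_\ell+\sum_z\alpha_\ell(z)\Ent_\ell(\pi_{\ell+1}(z))+d_\ell\log B
  +t_\ell\beta_{\ell+1}(J)^2\Bigr].
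\end{align*}
Sum this bound and~\eqref{eq:early} over the levels. Use~\eqref{eq:budget}, Lemmas~\ref{lem:coarse},
\ref{lem:entropy} and~\ref{lem:spectrum}, and $\sum_\ell\E d_\ell\le L$. We obtain
\[
  S(4t)\le\tfrac12S(t)+\tfrac14S(t)+O\bigl(N^{1/4}L+\log Q+L\log B\bigr)=\tfrac34S(t)+O(N^{1/4}L).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:signed}]
A constant observation gives $\Phi(t_*)\le t_*/N=N^{1/4}L$. Two applications of Lemma~\ref{lem:recursion} give
\[
  S(t_*)=\Phi(t_*)+S(16t_*)\le\tfrac9{16}S(t_*)+O(N^{1/4}L).
\]
Since $S(t_*)$ is finite, it is $O(N^{1/4}L)$. Lemma~\ref{lem:chaining} with $t=t_*$ completes the proof.
\end{proof}

\section{Lower Bound}
\label{sec:lower}

We now show that both terms of Theorem~\ref{thm:main} are needed. The main example combines a consistency test
with a majority vote. Two simpler examples cover very small samples and the dependence on $\delta$.

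\begin{theorem}[Lower bound for uniform sampling]\label{thm:lower}
There are absolute constants $c,\varepsilon_0>0$ such that the following holds. Let $r,q\ge2$,
$0<\varepsilon\le\varepsilon_0$, $0<\delta\le1/3$, and
\[
  1\le k\le c\,\varepsilon^{-2}\bigl(r^{5/2}\log^2q+r\log(1/\delta)\bigr).
\]
Then there are arbitrarily large instances for which uniform sampling gives
$\Prb(|\hOPT_k-\OPT|>\varepsilon)>\delta$.
\end{theorem}

\begin{proof}
Each example has a finite set of \emph{types} and a payoff $f^0$ that depends on types and labels. We take
equally many variables of each type, and let $f=f^0$ on tuples of distinct variables. The number of variables is
so large that the sample contains a repeated variable with arbitrarily small probability, and we ignore that
event.

\paragraph{Cover very small samples.}
If $k\le r^2/(16\varepsilon)$, take $f^0=1$. Then $\OPT$ is arbitrarily close to $1$, whereas
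$\hOPT_k\le e^{-r(r-1)/(2k)}\le e^{-4\varepsilon}<1-2\varepsilon$.

From now on $k>r^2/(16\varepsilon)$. Replacing $f$ by $f^0$ in~\eqref{eq:estimator} then changes the estimate by
at most $16\varepsilon$, so it suffices to produce an error of $18\varepsilon$ with $f^0$.

Let $\Maj(\beta)$ be the expectation of $\sign(s_1+\cdots+s_r)$ for independent signs of mean $\beta$, where
$\sign0=0$. For odd $r$ its derivative is $r\binom{r-1}{(r-1)/2}2^{1-r}(1-\beta^2)^{(r-1)/2}$, and for even $r$
the function is the same as for $r-1$. Thus $\Maj$ is odd and increasing, and
\begin{equation}\label{eq:majority}
  \min\{1,\beta\sqrt r\}\lesssim\Maj(\beta)\le2\min\{1,\beta\sqrt r\}\qquad(0\le\beta\le1).
\end{equation}
Set $c_0=1/200$. For a large absolute constant $C_1$ and small $\varepsilon_0$, the number
$y:=C_1\varepsilon/\sqrt r$ satisfies $y\le1/4$ and $c_0\Maj(y)/2\ge19\varepsilon$.

\paragraph{Account for the failure probability.}
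Suppose that $k\le c_1\varepsilon^{-2}r\log(1/\delta)$, where $c_1$ is a small absolute constant. Let the types
be the two signs, and let $f^0=(1+\sign(s_1+\cdots+s_r))/2$, regardless of the labels. Then $\OPT$ is arbitrarily
close to $1/2$, and the estimator fails when the sum $S$ of the sampled signs has $|S|\ge ky$.

If $ky^2\le1/16$, this event has probability at least $1/2$. Indeed, when $ky\le1$ its complement is $\{S=0\}$.
When $ky>1$, the complement consists of at most $2ky$ values of $S$, each of probability at most $k^{-1/2}$. If
$ky^2>1/16$, the usual lower bound on binomial tails gives probability at least $e^{-Cky^2}\ge\sqrt\delta$,
provided that $c_1$ is small.

\paragraph{Construct the main example.}
Take $c\le c_1/2$. In the remaining case,
\begin{equation}\label{eq:remaining}
  k\le2c\,\varepsilon^{-2}r^{5/2}\log^2q,\qquad r^{3/2}\log^2q\ge c_1/(2c).
\end{equation}
Let $b=\lfloor\log_2q\rfloor$ and $M=\lceil r^{3/2}\rceil$. The types are the tuples
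$(m,u,v,z)\in[M]\times\F_2^b\times\F_2^b\times\F_2$, and we call $m$ the \emph{block}. A label is a vector
$a\in\F_2^b$, and any surplus labels are read as $0$. A labeled variable casts the \emph{vote}
$(-1)^{z+\langle a,v\rangle}$. Two labeled variables \emph{conflict} if they lie in the same block and
$\langle a,u'\rangle\ne\langle a',u\rangle$. The payoff of an $r$-tuple is
\[
  f^0:=\tfrac12\,\mathbf 1_{\{\text{no conflict}\}}\bigl(1+c_0\sign(\text{sum of the votes})\bigr).
\]

\paragraph{Bound the true optimum.}
We claim that $\OPT\le1/2$. Fix a labeling with average vote $\beta$, and let $Y$ count the conflicting pairs
among $r$ independent uniform variables. Then
\begin{equation}\label{eq:soundness}
  2\,\E f^0\le1+c_0\Maj(\beta)-(1-c_0)\Prb(Y>0),
\end{equation}
so we may assume $\beta>0$.

Match the variables into twins whose types differ only in $z$. Twins with equal labels cast opposite votes, so at
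least a $\beta$ fraction of the twin pairs have distinct labels $a_0\ne a_1$. Half of the variables in their
block have $\langle a_0+a_1,u'\rangle=1$, and each of these conflicts with exactly one of the twins. Hence two
random variables conflict with probability at least $\beta/(4M)$, and $\E Y\ge\beta\sqrt r/32$.

Given one conflict, an overlapping pair is also in conflict with probability at most $1/M$. Disjoint pairs are
independent. Therefore $\E Y^2\le(\E Y)^2+3\E Y$, and
\[
  \Prb(Y>0)\ge\frac{\E Y}{3+\E Y}\ge\frac{\min\{1,\beta\sqrt r\}}{97}.
\]
By~\eqref{eq:majority} and the choice of $c_0$, the right side of~\eqref{eq:soundness} is at most $1$.

\paragraph{Fit the sample.}
Choose a symmetric matrix $\theta_m\in\F_2^{b\times b}$ for each block, and give the type $(m,u,v,z)$ the label
$\theta_mu$. Symmetry rules out all conflicts. Let $\hat\beta$ be the largest average vote on the sample among
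these labelings. The best of them has sampled $f^0$-value $(1+c_0\Maj(\hat\beta))/2$, so it remains to show that
$\Prb(\hat\beta\ge y)\ge1/2$.

We have $k/M\ge128$ when $\varepsilon_0$ is small. By Chebyshev's inequality, each block receives at least
$k/(2M)$ samples with probability at least $1/2$. Applying Lemma~\ref{lem:fit} below in every block gives
\[
  \E\hat\beta\gtrsim\min\bigl\{1,b\sqrt{M/k}\bigr\}.
\]
By~\eqref{eq:remaining}, $\E\hat\beta\ge2y$ when $c$ and $\varepsilon_0$ are small. One sample changes
$\hat\beta$ by at most $2/k$, so the bounded differences inequality gives
\[
  \Prb(\hat\beta<\E\hat\beta/2)\le\exp\bigl(-\Omega(\min\{k,Mb^2\})\bigr).
\]
This is at most $1/2$, because $k>1/(4\varepsilon_0)$ and $Mb^2\gtrsim c_1/c$.
\end{proof}

It remains to check that a symmetric matrix can overfit as much as its $\Theta(b^2)$ free entries suggest.

\begin{lemma}[Fitting one block]\label{lem:fit}
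Let $(u_i,v_i,z_i)$, $i\in[s]$, be independent and uniform in $\F_2^b\times\F_2^b\times\F_2$. The quantity
\[
  \E\max_{\theta=\theta^\top}\sum_{i=1}^s(-1)^{z_i+\langle\theta u_i,v_i\rangle}
\]
is nonnegative, and for $s\ge64$ it is $\Omega(\min\{s,b\sqrt s\})$.
\end{lemma}

\begin{proof}
The choice $\theta=0$ shows that the expectation is nonnegative, even conditionally on all $u_i,v_i$. For
$s\ge64$, fix a linear space of symmetric matrices of dimension $j=\min\{b(b+1)/2,\lfloor s/64\rfloor\}$.
Each nonzero $\theta$ has $\Prb(\langle\theta u_i,v_i\rangle=1)\ge1/4$. By Hoeffding's inequality, with
probability at least $1-2^je^{-s/32}\ge1/2$, every nonzero $\theta$ in this space has
$\langle\theta u_i,v_i\rangle=1$ for at least $s/8$ indices. On that event, the $2^j$ sign vectors
$((-1)^{\langle\theta u_i,v_i\rangle})_i$ are at pairwise distance at least $\sqrt{s/2}$. Sudakov minoration for
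the random signs $(-1)^{z_i}$ bounds the conditional expectation below by $\Omega(\min\{\sqrt{sj},s\})$.
\end{proof}

\section[Sample Complexity for Max-q-Cut]{Sample Complexity for Max-$q$-Cut}
\label{sec:cut}

For cuts, the dependence on $q$ disappears. The reason is that every vertex has a part to which it sends at most
a $1/q$ fraction of its weight, and Theorem~\ref{thm:signed} rewards small second moments.

Let $A$ be a symmetric matrix with zero diagonal and entries in $[0,1]$, and let
$f((u,a),(v,b))=A_{uv}\mathbf 1_{a\ne b}$. For uniform $p$, the Max-$q$-Cut value is $n^2\OPT/2$.

\begin{theorem}[Sampling approximates the Max-$q$-Cut value]\label{thm:cut}
For all $q\ge2$, $k\ge1$ and $0<\delta<1$, with probability at least $1-\delta$,
\[
  |\hOPT_k-\OPT|\lesssim\sqrt{\log(2/\delta)/k}.
\]
\end{theorem}

\begin{proof}
We use the interpolation from Lemma~\ref{lem:halving}, with uniform $\sigma$. We bound the sum involving $m_+$
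in~\eqref{eq:derivative}; the other sum is symmetric. Let $A_i(\omega)$ be the weight between $X_{i,+}$ and the
vertex of $\omega\in\Omega$. Let $A_{i,a}(\omega)$ equal $A_i(\omega)$ if $\omega$ has label $a$, and $0$
otherwise. Then
\[
  m_+(i)=\mu(A_i)-y_\mu(i),\qquad y_\mu(i):=\min_a\mu(A_{i,a})\in[0,1/q].
\]

\paragraph{Bound the degree term.}
Each of the $2k$ sampled vertices has mass at most $1/k$ under $\mu$, and $A_i(\omega)$ does not depend on the
label of $\omega$. Since $\E|\frac1k\sum_i\sigma_iA_i(\omega)|\le k^{-1/2}$ for fixed $\omega$, we get
$\E\frac1k\sum_i\sigma_i\mu(A_i)\le2/\sqrt k$.

\paragraph{Bound the minimum.}
Let $N=\lfloor\sqrt q\rfloor$ and $W_{i,a}(\omega_1,\ldots,\omega_N)=\prod_j(1-A_{i,a}(\omega_j))-1\in[-1,0]$.
For every probability measure $\mu$,
\[
  \max_aW_{i,a}(\mu^N)=(1-y_\mu(i))^N-1.
\]
At a maximizing label, the second moment of $W_{i,a}$ is at most $Ny_\mu(i)\le1/N$. So~\eqref{eq:hypothesis}
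holds for every choice of $\mu_\sigma$, and Theorem~\ref{thm:signed} gives
\[
  \E\max_{\mu\le2q\un}\frac1k\sum_i\sigma_i\bigl((1-y_\mu(i))^N-1\bigr)\lesssim\frac{N^{1/4}L}{\sqrt k}.
\]
On $[0,1/q]$, the map $y\mapsto(1-y)^N-1$ has a $(2/N)$-Lipschitz inverse. By contraction,
\[
  \E\max_{\mu\le2q\un}\frac1k\sum_i\sigma_i(-y_\mu(i))\lesssim\frac{N^{-3/4}L}{\sqrt k}\lesssim\frac1{\sqrt k}.
\]

Integrating~\eqref{eq:derivative} now gives $\E[\hOPT_k-\hOPT_{2k}]\lesssim k^{-1/2}$. Summing over successive
doublings, we get $\E\hOPT_k\le\OPT+O(k^{-1/2})$. A fixed optimal cut shows that $\E\hOPT_k\ge\OPT-1/k$. One
sample changes $\hOPT_k$ by at most $2/k$, so the bounded differences inequality completes the proof.
\end{proof}

\appendix

\section{Technical lemmas}
\label{app:tools}

\subsection{Relative entropy and Gaussian channels}

The Gibbs variational formula~\cite{blm13} states that a bounded random variable $Y$ satisfies
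\begin{equation}\label{eq:gibbs}
  \log\E e^Y=\sup_{\Prb'\ll\Prb}\bigl\{\E'Y-\KL(\Prb'\|\Prb)\bigr\}.
\end{equation}
For any fixed law $\nu$, the information $I(X;G)$ is at most the expected relative entropy of the law of $G$
given $X$ with respect to $\nu$. If $\Gamma$ is a standard Gaussian vector independent of $(X,U)$,
then~\cite{ct06}
\begin{equation}\label{eq:channel}
  I(X;X+\Gamma\mid U)\le\frac12\sum_j\log(1+\Var X_j).
\end{equation}

\subsection{Concentration inequalities}

Let $y\ge0$. We use the following three bounds~\cite{hoe63,blm13}.
\begin{itemize}
\item (Hoeffding.) A $U$-statistic $Y$ of order $r$ on $k\ge r$ independent, identically distributed samples,
with kernel in $[0,1]$, satisfies $\Prb(Y\le\E Y-y)\le\exp(-2\lfloor k/r\rfloor y^2)$.
\item (Bernstein.) A sum $Y$ of independent centered variables bounded by $b$ satisfies
$\Prb(|Y|\ge y)\le2\exp\bigl(-y^2/(2\Var Y+2by/3)\bigr)$.
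\item (Bounded differences.) If $Y$ is a function of $k$ independent variables, each of which can change it by
at most $b$, then each of the events $\pm(Y-\E Y)\ge y$ has probability at most $\exp(-2y^2/(kb^2))$.
\end{itemize}

\subsection{Contraction and Sudakov minoration}

Let $\mathcal T\subseteq\R^k$ be bounded and nonempty, and let $\sigma$ be uniform in $\{\pm1\}^k$. For every
$1$-Lipschitz function $\phi$, the contraction inequality~\cite{lt91} gives
\[
  \E\sup_{x\in\mathcal T}\sum_i\sigma_i\phi(x_i)\le\E\sup_{x\in\mathcal T}\sum_i\sigma_ix_i.
\]
If $\mathcal T\subseteq[-1,1]^k$ is finite and its points are at pairwise Euclidean distance at least $a$, then
Talagrand's Sudakov minoration for Bernoulli processes~\cite{tal21} gives
\[
  \E\max_{x\in\mathcal T}\sum_i\sigma_ix_i\gtrsim\min\bigl\{a\sqrt{\log|\mathcal T|},\,a^2\bigr\}.
\]

\end{document}
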